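\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{introtheorem}{Theorem}
\newcommand{\R}{\mathbf{R}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\Hi}{\mathbf{H}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\met}{\mathsf{d}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\PP}{\mathsf{P}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\GG}{\mathsf{G}}
\newcommand{\DD}{\mathsf{D}}
\newcommand{\p}{\mathsf{p}}
\newcommand{\h}{\mathsf{h}}
\newcommand{\ev}{\mathsf{E}}
\newcommand{\T}{\mathscr{T}}
\newcommand{\Leb}{\mathscr{L}}
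\newcommand{\Haus}{\mathscr{H}}
\newcommand{\Reg}{\mathcal{R}}
\newcommand{\One}{\mathbf{1}}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Hodge}{\vec{\Delta}}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Lip}{Lip}
\newcommand{\step}[2]{\textsc{Step #1.} \textit{#2}}

\begin{document}

\title[Heat kernel on 1-forms without dimension bounds]{Heat kernel on 1-forms without dimension bounds. Constant rank, short-time asymptotics, and Weyl's law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(M,\met,\m)$ be an arbitrary $\RCD(K,\infty)$ space. We prove that its cotangent module has a constant rank $n\in\N\cup\{\infty\}$, and that the heat kernel on $1$-forms constructed by Braun is a field of $n\times n$ matrices with a canonical restriction to the diagonal.

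Then we study this kernel for short times. If $n<\infty$, the space is $n$-rectifiable, $\m$ has a density $\theta$ w.r.t.~Hausdorff measure, and at almost every point $x$ the kernel has the leading term $\theta(x)^{-1}(4\pi t)^{-n/2}\e^{-\met^2(x,y)/4t}\,\Id$. If $n=\infty$, its diagonal grows faster than every power of $1/t$.

We conclude with a sharp trace inequality and with Weyl's law for the Hodge Laplacian, which holds in particular on all compact noncollapsed spaces. The main tool is a dimension-free estimate for the derivative of the functional heat kernel along the diagonal action of a gradient vector field.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout, $(M,\met,\m)$ is an $\RCD(K,\infty)$ space, $K\in\R$, which is not a single point, and $\m$ has full support. Let $(\PP_t)_{t\ge0}$ be its functional heat flow, with kernel $\p$. Let $(\HH_t)_{t\ge 0}$ be the heat flow of Gigli's Hodge Laplacian $\Hodge$ on the cotangent module $L^2(T^*M)$ \cite{Gig}.

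Braun \cite[Thm.~3.15]{Bra} proved the Hess--Schrader--Uhlenbrock inequality
\begin{equation}\label{HSU}
|\HH_t\omega|\le \e^{-Kt}\,\PP_t|\omega|\quad\m\text{-a.e.}
\end{equation}
From it he deduced his main result \cite[Thm.~6.5]{Bra}: $\HH_t$ has a unique kernel, understood as an $L^0$-bilinear map $(\eta,\omega)\mapsto\h_t[\eta,\omega]\in L^0(M^2)$. Inequality \eqref{HSU} has since been extended to tamed Dirichlet spaces \cite{Bra2,Kuw}, and Misumi \cite{Mis} has recently represented dominated semigroups by stochastic transports.

These results do not say what the kernel looks like. On a weighted Riemannian manifold it is a square matrix, and for small times it is close to a Gaussian multiple of the identity. On an $\RCD(K,\infty)$ space, three things are missing even to state this. The fibers of $L^2(T^*M)$ were not known to have the same dimension, an element of $L^0(M^2)$ has no values on the diagonal, and no volume density was available to normalize the Gaussian. We supply all three and prove the asymptotics, with no additional hypothesis on the space.

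\subsubsection*{Pointwise heat kernel}
Let $\Hi_n:=\R^n$ for $n\in\N=\{1,2,\dots\}$ and $\Hi_\infty:=\ell^2$.

\begin{introtheorem}[see Theorems \ref{Th:rank} and \ref{Th:kernel}]\label{A}
There is $n\in\N\cup\{\infty\}$ such that $L^2(T^*M)$ is isomorphic to $L^2(M;\Hi_n)$ as a Hilbert module. Under any such identification, $\HH_t$ has an integral kernel $\h_t(x,y)\colon\Hi_n\to\Hi_n$, defined for all $t>0$ and all $x,y$ in one set of full measure. For all these arguments it is symmetric, obeys Chapman--Kolmogorov's equation, and satisfies
\[
\|\h_t(x,y)\|\le\e^{-Kt}\,\p_t(x,y).
\]
Any two such kernels agree on $(0,\infty)\times M_1^2$ for a set $M_1$ of full measure.
\end{introtheorem}

Braun's theorem is recovered by setting $\h_t[\eta,\omega](x,y):=\langle\eta(x),\h_t(x,y)\,\omega(y)\rangle$.

The substantial part of Theorem \ref{A} is its first sentence. Constancy of the dimension is due to Colding--Naber \cite{CN} for Ricci limits and to Bru\`e--Semola \cite{BS} for $\RCD(K,N)$ spaces with $N<\infty$; see \cite{GP2} for the passage to modules. We keep the plan of \cite{BS}, which is to show that flows of gradient fields preserve the dimension. The estimates in \cite{BS} rest on volume doubling and Green function bounds, which are unavailable if $N=\infty$. We show instead that such a flow, run for time $r$, preserves the transition probabilities of $\PP_t$ up to an error $O(r)$ in total variation, \emph{uniformly as $t\to0$}. The proof applies the interpolation behind the commutator estimate of Ambrosio--Trevisan \cite{AT} to functions of two variables. We then detect the rank by a functional of the transition probabilities which makes no reference to $\met$.

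\subsubsection*{Short-time asymptotics}
By Theorem \ref{A}, $\h_t(x,x)$ is well-defined for $\m$-a.e.~$x$, simultaneously for all $t$. Let $\alpha_n$ be the volume of the unit ball in $\R^n$. Our main result is the following dichotomy.

\begin{introtheorem}[see Corollary \ref{Cor:infinite} and Theorems \ref{Th:rect} and \ref{Th:asymp}]\label{B}
If $n<\infty$, then for $\m$-a.e.~$x$ the limit $\theta(x):=\lim_{r\to0}\m[B_r(x)]/\alpha_nr^n$ exists in $(0,\infty)$, and
\begin{gather}
\lim_{t\to0}\,(4\pi t)^{n/2}\,\h_t(x,x)=\theta(x)^{-1}\,\Id,\label{diag}\\
\lim_{t\to0}\int_M\Big\|\h_t(x,y)-\frac{\e^{-\met^2(x,y)/4t}}{\theta(x)\,(4\pi t)^{n/2}}\,\Id\Big\|\dd\m(y)=0.\label{offdiag}
\end{gather}
Moreover, $\m=\theta\,\Haus^n|_\Reg$ for a countably $n$-rectifiable Borel set $\Reg$.

If $n=\infty$, then for $\m$-a.e.~$x$, every $k\in\N$ and every $v\ne0$,
\[
\lim_{t\to0}t^k\,\langle\h_t(x,x)v,v\rangle=\infty.
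\]
\end{introtheorem}

To our knowledge, \eqref{diag} and \eqref{offdiag} are new even on $\RCD(K,N)$ spaces with $N<\infty$. On those spaces, the functional analogue of \eqref{diag} is due to \cite{AHT,ZZ}, rectifiability to \cite{MN}, and the formula for $\m$ to \cite{DMR,GP1,KM}. We use none of these results. Our starting point is the bound $n/2t+O(1)$ for the trace of the Fisher information of $\p_t$. This quantity has been exploited in smooth settings in \cite{Bam,CK,Ge}; see \cite{Ren} for related entropy methods when $N<\infty$. From it we derive that $\p_t(x,\cdot)$ is nearly Gaussian in a chart. Comparison with Tamanini's upper bound \cite{Tam} then forces the chart to be nearly isometric.

As a byproduct, we answer a question of Brena--Gennaioli \cite{BG}: every $\RCD(K,\infty)$ space with reference measure $\Haus^k$ is an $\RCD(K,k)$ space, without their rectifiability assumption. See Corollary \ref{Cor:BG}.

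For $n=\infty$ we also identify $\h_t(x,\cdot)$ to leading order with $\p_t(x,\cdot)\,\Id$ in an integrated sense, see Lemma \ref{Le:L1}. We do not decide whether $\h_t(x,x)/\p_t(x,x)$ tends to $\Id$ in that case.

\subsubsection*{Trace inequality and Weyl's law}
The first assertion below was stated in \cite[Thm.~6.10]{Bra} under the $\RCD^*(K,N)$ condition.

\begin{introtheorem}[see Theorem \ref{Th:Weyl}]\label{C}
Let $n<\infty$. Then $\tr\HH_t\le n\,\e^{-Kt}\tr\PP_t$ for every $t>0$. If the functional Weyl law $(4\pi t)^{n/2}\tr\PP_t\to\Haus^n[\Reg]<\infty$ holds, then $\Hodge$ has discrete spectrum, and its eigenvalue counting function satisfies
\[
\vec N(\lambda)\sim\frac{n\,\alpha_n}{(2\pi)^n}\,\Haus^n[\Reg]\,\lambda^{n/2}\quad\text{as }\lambda\to\infty.
\]
This is the case whenever $M$ is compact and $\m=\Haus^n$.
\end{introtheorem}

Some hypothesis is needed here. On the compact examples of \cite{DHPW}, the exact eigenforms alone are already too numerous for growth of order $\lambda^{n/2}$.

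\subsubsection*{Organization}
Section \ref{S2} lists the results we quote and proves three preliminary lemmata. Section \ref{S3} shows that the rank is constant. In Section \ref{S4} we construct the kernel and bound its diagonal from below, which settles the case $n=\infty$. Section \ref{S5} treats the case $n<\infty$ and proves Theorem \ref{C}.

\section{Heat flow and calculus under synthetic Ricci bounds}\label{S2}

\subsection{The functional heat flow}

\subsubsection*{Notation}
We refer to \cite{AGMR,AGS1,AGS2,Sav,Stu} for the following facts. $M$ is a length space with the Sobolev-to-Lipschitz property, and $\m[B_r(z)]\le C\e^{Cr^2}$ for every $z\in M$ and a suitable $C$. There are probability measures $\nu_t^x=\p_t(x,\cdot)\,\m$, converging weakly to $\delta_x$ as $t\to0$, such that $\PP_tf(x)=\int f\dd\nu_t^x$. We always use this version of $\PP_tf$. It is Lipschitz if $f$ is bounded. Gradients of locally Lipschitz functions are defined by locality. We write $\|\cdot\|_p$ for $L^p$-norms w.r.t.~$\m$, and
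\[
\mu_t:=\p_t\,\m^{\otimes2},\qquad \tau_t:=\int_0^t\e^{2Ks}\dd s=t+O(t^2).
\]

\subsubsection*{Functional inequalities}
For $f\in W^{1,2}(M)$,
\begin{equation}\label{BE}
|\nabla\PP_tf|\le\e^{-Kt}\,\PP_t|\nabla f|\quad\m\text{-a.e.}
\end{equation}
If $|\nabla f|$ is bounded, then $\e^{-Kt}(\PP_t|\nabla f|^2)^{1/2}$ is an upper gradient of $\PP_tf$. The reverse and the local Poincar\'e inequality, for bounded Borel and bounded Lipschitz $f$ respectively, read
\begin{align}
2\tau_t\,|\nabla\PP_tf|^2&\le\PP_t(f^2)-(\PP_tf)^2\quad\m\text{-a.e.},\label{RP}\\
\PP_t(f^2)-(\PP_tf)^2&\le2\tau_t\,\e^{-2Kt}\,\PP_t|\nabla f|^2\quad\text{on }M.\label{LP}
\end{align}
Wang's Harnack inequality \cite{Li} states that for Borel $f\ge0$ and all $x,y\in M$,
\begin{equation}\label{Har}
(\PP_tf(x))^2\le\e^{\met^2(x,y)/2\tau_t}\,\PP_t(f^2)(y).
\end{equation}
By \cite{Tam}, for every $\varepsilon>0$ there is $C_\varepsilon$ such that for $t\le1$,
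\begin{equation}\label{Gauss}
\p_t(x,y)\le C_\varepsilon\,\m[B_{\sqrt t}(x)]^{-1/2}\,\m[B_{\sqrt t}(y)]^{-1/2}\,\e^{-\met^2(x,y)/(4+\varepsilon)t}.
\end{equation}
The Davies--Gaffney bound, see e.g.~\cite{AH}, says that for bounded Borel sets $A,B$,
\begin{equation}\label{DG}
\mu_t[A\times B]\le\m[A]^{1/2}\,\m[B]^{1/2}\,\e^{-\met^2(A,B)/4t}.
\end{equation}
Conservation of mass and the spectral theorem give, for $f\in W^{1,2}(M)$,
\begin{equation}\label{incr}
\int_{M^2}|f(x)-f(y)|^2\dd\mu_t=2\int_Mf\,(f-\PP_tf)\dd\m\le2t\,\|\nabla f\|_2^2.
\end{equation}
Lastly, by Stein's maximal theorem \cite[Ch.~III]{Ste}, every $f\in L^2(M)$ satisfies $\|\sup_t\PP_t|f|\|_2\le C\|f\|_2$, and $\PP_tf\to f$ $\m$-a.e.~as $t\to0$. If $f$ is bounded and Borel, we apply this to $\One_B$ and $\One_B|f-q|$, for balls $B$ and rational $q$, and obtain
\begin{equation}\label{Lebpt}
\lim_{t\to0}\PP_t|f-f(x)|(x)=0\quad\text{for }\m\text{-a.e. }x.
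\end{equation}

\begin{lemma}\label{Le:local}
The kernel $\p_t$ has a positive continuous version, and $x\mapsto\p_t(x,\cdot)$ is continuous in $W^{1,2}(M)$. For $\Lambda\ge1$ there is $C_\Lambda=C(K,\Lambda)$ such that for all $t\le1$, $x\in M$, $y\in B:=B_{\Lambda\sqrt t}(x)$ and all balls $B'$,
\[
\p_t(x,y)+\sqrt t\,\Lip\big(\p_t(x,\cdot)|_B\big)\le\frac{C_\Lambda}{\m[B]},\qquad
\p_t(x,y)\ge\frac{\nu^x_{t/2}[B']^3}{C_\Lambda\,\m[B']}.
\]
\end{lemma}

\begin{proof}
Averaging \eqref{Har} over $B$ gives $|\PP_sf|\le C_\Lambda\,\m[B]^{-1/2}\|f\|_2$ on $B_{2\Lambda\sqrt t}(x)$ for $s\in[t/4,t]$. Apply this also to $|\nabla\PP_{t/4}f|$, whose $L^2$-norm is at most $Ct^{-1/2}\|f\|_2$. By \eqref{BE}, a cutoff and the Sobolev-to-Lipschitz property,
\[
\sup_B|\PP_{t/2}f|+\sqrt t\,\Lip(\PP_{t/2}f|_B)\le C_\Lambda\,\m[B]^{-1/2}\,\|f\|_2
\]
for $f\in L^2\cap L^\infty$. By duality, the density $q^y$ of $\nu^y_{t/2}$ is a bounded Lipschitz function of $y\in B$ with values in $L^2(M)$, with the same constants. The version $\p_t(x,y):=\int q^xq^y\dd\m=\PP_{t/2}q^x(y)$ thus has the stated continuity and upper bounds. Next, \eqref{Har} for $f=(q^x)^{1/2}$ and H\"older's inequality yield
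\[
C_\Lambda\,\p_t(x,y)\ge\Big[\int_M(q^x)^{3/2}\dd\m\Big]^2\ge\nu^x_{t/2}[B']^3/\m[B'].
\]
For $t>1$ the same proof works with constants depending on $t$.
\end{proof}

For this version, \eqref{Gauss} and Chapman--Kolmogorov's equation hold everywhere, and $\p_t(x,x)=\|\p_{t/2}(x,\cdot)\|_2^2$ is nonincreasing in $t$.

\subsection{Test functions, flows, and charts}

\subsubsection*{Second order calculus}
We use the test class
\[
\T:=\{f\in\mathrm{Dom}(\Delta)\cap L^\infty:\ |\nabla f|\in L^\infty,\ \Delta f\in W^{1,2}\cap L^\infty\}.
\]
It is $\PP_t$-invariant, and it has a countable subset $\T_0$ which is dense in $W^{1,2}(M)$. Every $f\in L^2\cap L^\infty$ is the $L^2$-limit of a uniformly bounded sequence in $\T$. By \cite{Sav} and \cite[Sec.~3.3]{Gig}, for $u,f,g\in\T$ we have $\langle\nabla f,\nabla g\rangle\in W^{1,2}\cap L^\infty$, the pointwise Hilbert--Schmidt norm of $\Hess u$ is in $L^2(M)$, and
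\begin{equation}\label{Hess}
\begin{split}
2\Hess u(\nabla f,\nabla g)={}&\langle\nabla f,\nabla\langle\nabla u,\nabla g\rangle\rangle+\langle\nabla g,\nabla\langle\nabla u,\nabla f\rangle\rangle\\
&-\langle\nabla u,\nabla\langle\nabla f,\nabla g\rangle\rangle.
\end{split}
\end{equation}

For $F=(f_1,\dots,f_k)\in\T^k$, let $\Gamma=\Gamma_F$ be a bounded Borel version of the Gram matrix $[\langle\nabla f_i,\nabla f_j\rangle]$. Set
\[
A_k:=\bigcup_{F\in\T_0^k}\{\det\Gamma_F>0\}.
\]
Up to a null set, this is where $L^2(T^*M)$ has local dimension at least $k$ \cite[Sec.~1.4]{Gig}. Any $k$ vector fields have a singular Gram matrix $\m$-a.e.~outside $A_k$. If the local dimension equals $n$ $\m$-a.e., a measurable orthonormal frame identifies $L^2(T^*M)$ and $L^2(TM)$ with $L^2(M;\Hi_n)$ \cite[Thm.~1.4.11]{Gig}.

\subsubsection*{Regular Lagrangian flows}
Let $u\in\T$ and $L:=\|\Delta u\|_\infty$. By \cite{AT}, $\nabla u$ has a regular Lagrangian flow. This is a Borel map $X\colon[0,1]\times M\to M$ with $(X_r)_\sharp\m=\rho_r\,\m$, $\rho_r\le\e^{Lr}$, and
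\begin{equation}\label{flow}
f\circ X_r=f+\int_0^r\langle\nabla u,\nabla f\rangle\circ X_\sigma\dd\sigma\quad\m\text{-a.e.},\quad f\in W^{1,2}(M).
\end{equation}
Moreover, every measure on integral curves whose marginals are bounded by a multiple of $\m$ is concentrated on flow lines \cite[Sec.~8]{AT}. Applied to reversed trajectories, this shows that the time $r$ flows of $\nabla u$ and $-\nabla u$ are inverse to each other $\m$-a.e. Hence
\begin{equation}\label{compr}
\e^{-Lr}\le\rho_r\le\e^{Lr}.
\end{equation}

\subsubsection*{Charts}
Let $F\in\T^k$. We call $x$ \emph{$F$-regular} if $\det\Gamma(x)>0$ and $\PP_t|\Gamma-\Gamma(x)|(x)\to0$ as $t\to0$. By \eqref{Lebpt}, this is true for $\m$-a.e.~$x\in\{\det\Gamma>0\}$. For such $x$, set
\[
|a|_x:=|\Gamma(x)^{-1/2}a|,\qquad\xi_t=\xi_t^x:=(2t)^{-1/2}\,\Gamma(x)^{-1/2}\,(F-F(x)).
\]
Let $\gamma$ be the standard Gaussian density on $\R^k$ and $\GG\chi:=\gamma*\chi$. The class $C_b^\infty$ consists of the bounded smooth functions all of whose derivatives are bounded.

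\begin{lemma}\label{Le:CLT}
Let $x$ be $F$-regular. As $t\to0$, $(\xi_t)_\sharp\nu_t^x$ converges weakly to $\gamma\,\Leb^k$, and for every $\chi\in C_b^\infty(\R^k)$,
\[
\int_M|\PP_t(\chi\circ\xi_t)-(\GG\chi)\circ\xi_t|\dd\nu_t^x\to0.
\]
\end{lemma}

\begin{proof}
Let $\chi_\sigma$ solve $\partial_\sigma\chi_\sigma=\Delta\chi_\sigma/2$ on $\R^k$ with $\chi_0=\chi$, and put $\phi_s:=\chi_{1-s/t}\circ\xi_t$. Up to an additive constant, $\phi_s\in\mathrm{Dom}(\Delta)$. By the chain rule,
\[
|(\partial_s+\Delta)\phi_s|\le C\,t^{-1}\,|\Gamma-\Gamma(x)|+C\,t^{-1/2}.
\]
Integrating the derivative of $s\mapsto\PP_s\phi_s$ gives
\[
|\PP_t(\chi\circ\xi_t)-(\GG\chi)\circ\xi_t|\le C\sqrt t+\frac Ct\int_0^t\PP_s|\Gamma-\Gamma(x)|\dd s.
\]
Both sides are continuous, so this holds everywhere. Evaluation at $x$ gives the first claim, and integration against $\nu_t^x$ gives the second.
\end{proof}

\begin{lemma}\label{Le:ac}
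Let $E\subset\{\det\Gamma>0\}$ be a bounded Borel set. Then $F_\sharp(\m|_E)\ll\Leb^k$. For $\m$-a.e.~$x\in E$ there is $\theta_E(x)\in(0,\infty)$ such that
\[
(2t)^{-k/2}\,(\xi_t^x)_\sharp(\m|_E)\to\theta_E(x)\,\Leb^k\quad\text{as }t\to0
\]
in total variation on bounded sets.
\end{lemma}

\begin{proof}
We use Malliavin's argument \cite{Mal}. Let $\psi\ge\One_E$ be Lipschitz with bounded support. The field $Y_i:=\psi\sum_j(\operatorname{adj}\Gamma)_{ij}\nabla f_j$ has integrable divergence, so for $\phi\in C_c^\infty(\R^k)$,
\[
\Big|\int_M\partial_i\phi(F)\,\psi\det\Gamma\dd\m\Big|=\Big|\int_M\langle\nabla(\phi\circ F),Y_i\rangle\dd\m\Big|\le C\sup|\phi|.
\]
Thus $F_\sharp(\psi\det\Gamma\,\m)$ has a BV density, whence $F_\sharp(\m|_E)=\vartheta\,\Leb^k$ for some $\vartheta$. For $\m$-a.e.~$x\in E$, $F(x)$ is a Lebesgue point of $\vartheta$ with $0<\vartheta(F(x))<\infty$. The claim follows with $\theta_E(x):=\vartheta(F(x))\,(\det\Gamma(x))^{1/2}$.
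\end{proof}

\section{Constancy of the rank}\label{S3}

\subsection{A dimension-free commutator estimate}
Fix $u\in\T$ with flow $X$. For $f,g\in L^2(M)$, set
\[
Q_t(g,f):=\int_M\big[g\,\langle\nabla u,\nabla\PP_tf\rangle+f\,\langle\nabla u,\nabla\PP_tg\rangle\big]\dd\m.
\]
The function $\beta_t$ below is the derivative of $\log\p_t$ along $(\nabla u,\nabla u)$. Each of its two summands has size $t^{-1/2}$, but the sum stays bounded.

\begin{proposition}\label{Pr:comm}
For every $t\in(0,1]$ there is $\beta_t\in L^2(\mu_t)$ such that
\begin{gather*}
Q_t(g,f)=\int_{M^2}g(x)\,f(y)\,\beta_t(x,y)\dd\mu_t(x,y)\quad\text{for all }f,g\in L^2\cap L^\infty,\\
\|\beta_t\|_{L^2(\mu_t)}\le C_u:=\e^{2|K|}\big(\pi\,\|\Hess u\|_2+2\,\|\nabla\Delta u\|_2+\|\Delta u\|_2\big).
\end{gather*}
\end{proposition}

\begin{proof}
\step{1}{Interpolation.} Let $f,g\in\T$. Put $g^s:=\PP_sg$, $f^s:=\PP_{t-s}f$ and $I(s):=\int g^s\langle\nabla u,\nabla f^s\rangle\dd\m$. Integration by parts and \eqref{Hess} give
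\begin{align*}
I'(s)&=\int_M\big[\Delta g^s\langle\nabla u,\nabla f^s\rangle+\Delta f^s\langle\nabla u,\nabla g^s\rangle+g^s\,\Delta f^s\,\Delta u\big]\dd\m\\
&=\int_M\big[-2\Hess u(\nabla g^s,\nabla f^s)+\Delta u\,\big(\langle\nabla g^s,\nabla f^s\rangle+g^s\Delta f^s\big)\big]\dd\m\\
&=-\int_M\big[2\Hess u(\nabla g^s,\nabla f^s)+g^s\langle\nabla\Delta u,\nabla f^s\rangle\big]\dd\m.
\end{align*}
Since $Q_t(g,f)=I(0)-I(t)-\int f\,\PP_tg\,\Delta u\dd\m$, we obtain
\begin{equation}\label{Qid}
\begin{split}
Q_t(g,f)={}&\int_0^t\!\int_M\big[2\Hess u(\nabla g^s,\nabla f^s)+g^s\langle\nabla\Delta u,\nabla f^s\rangle\big]\dd\m\dd s\\
&-\int_Mf\,\PP_tg\,\Delta u\dd\m.
\end{split}
\end{equation}

\step{2}{Tensorization.} Let $\Phi(x,y)=\sum_ig_i(x)f_i(y)$ be a finite sum with $f_i,g_i\in\T$. Define $N_s\ge0$ by
\[
N_s^2:=\sum_{i,j}\PP_s(g_ig_j)\,\PP_{t-s}(f_if_j).
\]
By symmetry of $\PP_s$, we have $\|N_s\|_2=\|\Phi\|_{L^2(\mu_t)}$. Applying \eqref{RP} and Jensen's inequality to linear combinations shows that, as symmetric matrices and $\m$-a.e.,
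\[
2\tau_s\,[\langle\nabla g_i^s,\nabla g_j^s\rangle]\le[\PP_s(g_ig_j)],\qquad[g_i^sg_j^s]\le[\PP_s(g_ig_j)].
\]
The same holds for the $f_i$ with $t-s$ in place of $s$. On nonnegative matrices, $\tr(AB)$ is monotone in both $A$ and $B$. Therefore
\[
\Big|\sum_i\nabla g_i^s\otimes\nabla f_i^s\Big|^2\le\frac{N_s^2}{4\tau_s\tau_{t-s}},\qquad\Big|\sum_ig_i^s\,\nabla f_i^s\Big|^2\le\frac{N_s^2}{2\tau_{t-s}}.
\]
Now sum \eqref{Qid} over $i$. Its last integrals add up to $\int\Phi(x,y)\,\Delta u(y)\dd\mu_t$. Using Cauchy--Schwarz's inequality, $\tau_s\ge\e^{-2|K|}s$ and $\int_0^t(s(t-s))^{-1/2}\dd s=\pi$, we get
\[
\Big|\sum_iQ_t(g_i,f_i)\Big|\le C_u\,\|\Phi\|_{L^2(\mu_t)}.
\]
Riesz' theorem provides $\beta_t$. The identity extends from $\T$ to $L^2\cap L^\infty$ by bounded approximation in $L^2(M)$.
\end{proof}

\begin{proposition}\label{Pr:TV}
There is $C<\infty$ with the following property. For all $t,r\in(0,1]$ there is a Borel function $\varepsilon_{t,r}\ge0$ with $\|\varepsilon_{t,r}\|_2\le Cr$ such that
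\[
|\PP_t(f\circ X_r)(x)-\PP_tf(X_r(x))|\le2\,\varepsilon_{t,r}(x)+Cr
\]
for every $x\in M$ and every Borel function $f$ with $|f|\le1$.
\end{proposition}

\begin{proof}
For $f\in L^1\cap L^\infty$, define $f_\sigma\in L^1\cap L^\infty$ by $f_\sigma\,\m=(X_\sigma)_\sharp(f\,\m)$. The operator $Y:=\langle\nabla u,\nabla\PP_{t/2}\,\cdot\,\rangle$ is bounded on $L^2(M)$. By \eqref{flow}, the curve $\sigma\mapsto\PP_{t/2}f_\sigma$ is Lipschitz in $L^2(M)$ with derivative $Y^*f_\sigma$. Hence, for $f,g\in L^1\cap L^\infty$,
\[
\int_Mg_r\,\PP_tf_r\dd\m-\int_Mg\,\PP_tf\dd\m=\int_0^rQ_t(g_\sigma,f_\sigma)\dd\sigma.
\]
By Proposition \ref{Pr:comm}, this means that for $\m^{\otimes2}$-a.e.~$(x,y)$,
\[
\p_t(X_r(x),X_r(y))-\p_t(x,y)=\int_0^r(\beta_t\p_t)(X_\sigma(x),X_\sigma(y))\dd\sigma.
\]
The function $b_t(x):=\int|\beta_t(x,\cdot)|\dd\nu_t^x$ has $\|b_t\|_2\le C_u$. By \eqref{compr}, for $\m$-a.e.~$x$,
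\[
\varepsilon_{t,r}(x):=\int_M|\p_t(X_r(x),X_r(y))-\p_t(x,y)|\dd\m(y)\le\e^L\int_0^rb_t(X_\sigma(x))\dd\sigma,
\]
so that $\|\varepsilon_{t,r}\|_2\le Cr$. If $0\le g\le1$, then again by \eqref{compr},
\begin{align*}
\PP_t(g\circ X_r)(x)&\le\int_Mg(X_r(y))\,\p_t(X_r(x),X_r(y))\dd\m(y)+\varepsilon_{t,r}(x)\\
&\le\e^{Lr}\,\PP_tg(X_r(x))+\varepsilon_{t,r}(x).
\end{align*}
It remains to take $g=(1\pm f)/2$.
\end{proof}

\subsection{Detecting the rank}
Fix $k\in\N$ and write $A:=A_k$. For a symmetric $k\times k$ matrix $B$, let $\Psi(B):=\tr B-\lambda_{\min}(B)$. This is a Lipschitz function of $B$. For a bounded Borel map $V\colon M\to\R^k$, set
\begin{align*}
\Cov_tV&:=\PP_t(V\otimes V)-\PP_tV\otimes\PP_tV,\\
\DD_tV&:=\PP_t\big(\Psi(\Cov_tV)\big)-\tr\Cov_t(\PP_tV).
\end{align*}

\begin{lemma}\label{Le:detect}
There is $\kappa=\kappa(k)<\infty$ such that the following hold.
\begin{enumerate}[label=\textnormal{(\roman*)}]
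\item \textnormal{\textsc{Small rank.}} If $|V|\le\kappa$, then everywhere on $M$,
\[
\DD_tV\ge-\kappa^2\,\big(\PP_t\One_A+|\e^{-2Kt}-1|\big).
\]
\item \textnormal{\textsc{Large rank.}} For $\m$-a.e.~$x\in A$ there are maps $V_t$ with $|V_t|\le\kappa$ and $\DD_tV_t(x)\le-1/2$ for all small $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (i) holds for any $\kappa$. By \eqref{RP}, the matrix $B:=2\tau_t[\langle\nabla\PP_tV_i,\nabla\PP_tV_j\rangle]$ obeys $0\le B\le\Cov_tV$ $\m$-a.e. In particular $\tr B\le\kappa^2$. Outside $A$ it is $\m$-a.e.~singular. Computing the trace in an orthonormal basis which contains a vector from its kernel, we find $\tr B\le\Psi(\Cov_tV)$ there. Thus
\[
\tr B\le\Psi(\Cov_tV)+\kappa^2\,\One_A\quad\m\text{-a.e.}
\]
On the other hand, $\tr\Cov_t(\PP_tV)\le\e^{-2Kt}\,\PP_t(\tr B)$ by \eqref{LP}. This proves (i).

For (ii), define $\DD\chi$ for maps $\chi\colon\R^k\to\R^k$ like $\DD_tV$, with $\GG$ in place of $\PP_t$. The identity map gives the value $(k-1)-k=-1$. The maps $\chi(a)=(R\tanh(a_i/R))_i$ are $1$-Lipschitz and tend to the identity as $R\to\infty$. By dominated convergence, one of them has $\DD\chi(0)<-1/2$. Let $\kappa:=\sup|\chi|$.

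Almost every $x\in A$ is $F$-regular for some $F\in\T_0^k$. Take $V_t:=\chi\circ\xi_t^x$. By Lemma \ref{Le:CLT}, applied to $\chi_i$ and $\chi_i\chi_j$, we may replace $\PP_tV_t$ and $\PP_t(V_t\otimes V_t)$ in $\DD_tV_t(x)$ by $(\GG\chi)\circ\xi_t$ and $\GG(\chi\otimes\chi)\circ\xi_t$, at the cost of an error $o(1)$. The weak convergence in the same lemma then gives $\DD_tV_t(x)\to\DD\chi(0)$.
\end{proof}

\begin{theorem}[Constant rank]\label{Th:rank}
There is $n\in\N\cup\{\infty\}$ such that $L^2(T^*M)$ has local dimension $n$ $\m$-a.e.
\end{theorem}

\begin{proof}
Since $M$ is not a point, the Sobolev-to-Lipschitz property gives $\m[A_1]>0$. It thus suffices to show that $A=A_k$ or its complement is negligible.

\step{1}{Flows preserve $A$ to second order.} Let $u\in\T$ with flow $X$, and let $|V|\le\kappa$. By Proposition \ref{Pr:TV},
\[
|\PP_t(V\circ X_r)-(\PP_tV)\circ X_r|+|\Cov_t(V\circ X_r)-(\Cov_tV)\circ X_r|\le C(\varepsilon_{t,r}+r).
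\]
Insert this into $\DD_t(V\circ X_r)$ and use Proposition \ref{Pr:TV} again for the outer $\PP_t$. This yields
\begin{equation}\label{Dstab}
|\DD_t(V\circ X_r)-(\DD_tV)\circ X_r|\le C\,(\varepsilon_{t,r}+\PP_t\varepsilon_{t,r}+r)
\end{equation}
everywhere, with $C$ independent of $t$, $r$ and $V$.

Let $Z_r:=X_r^{-1}(A)\setminus A$. For $\m$-a.e.~$x\in Z_r$, we have $\PP_t\One_A(x)\to0$ by \eqref{Lebpt}, and Lemma \ref{Le:detect}(ii) applies at $X_r(x)$ by \eqref{compr}. With the maps $V_t$ belonging to $X_r(x)$, Lemma \ref{Le:detect}(i) shows that the left side of \eqref{Dstab} at $x$ is at least $1/2-o(1)$. If $Cr\le1/4$, it follows that
\[
\liminf_{j\to\infty}\,(\varepsilon_{1/j,r}+\PP_{1/j}\varepsilon_{1/j,r})\ge\frac1{4C}\quad\m\text{-a.e. on }Z_r.
\]
Squaring and using Fatou's lemma, we obtain $\m[Z_r]=O(r^2)$.

\step{2}{Differentiation at $r=0$.} Let $\phi\ge0$ be Lipschitz with bounded support. By Step 1,
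\begin{equation}\label{second}
\int_A\phi\,\rho_r\dd\m=\int_{X_r^{-1}(A)}\phi\circ X_r\dd\m\le\int_A\phi\circ X_r\dd\m+O(r^2).
\end{equation}
By \eqref{flow}, \eqref{compr} and density, $f\circ X_r\to f$ in $L^1(M)$ for every $f\in L^1(M)$. Hence $(\phi\circ X_r-\phi)/r\to\langle\nabla u,\nabla\phi\rangle$ in $L^1(M)$. Since $\phi$ is arbitrary and $(\rho_r-1)/r$ is uniformly bounded, the latter converges to $-\Delta u$ weakly$^*$ in $L^\infty(M)$. Subtract $\int_A\phi\dd\m$ in \eqref{second}, divide by $r$ and let $r\to0$. Doing the same for $-u$, we arrive at
\[
-\int_A\phi\,\Delta u\dd\m=\int_A\langle\nabla u,\nabla\phi\rangle\dd\m.
\]
This extends to all $\phi\in W^{1,2}(M)$ by linearity and density.

\step{3}{Irreducibility.} By Step 2, $s\mapsto\int_A\PP_sg\,\PP_{t-s}f\dd\m$ is constant for $f,g\in\T$. Thus $\int_Ag\,\PP_tf\dd\m=\int_Af\,\PP_tg\dd\m$ for all $f,g\in L^2(M)$. Taking indicator functions of bounded subsets of $A$ and $M\setminus A$ gives $\mu_t[A\times(M\setminus A)]=0$. As $\p_t>0$, the claim follows.
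\end{proof}

From now on we identify $L^2(T^*M)$ and $L^2(TM)$ with $L^2(M;\Hi_n)$ through an arbitrary fixed measurable orthonormal frame.

\section{Pointwise heat kernel}\label{S4}

\subsection{Construction}

\begin{definition}\label{Def:kernel}
A \emph{pointwise heat kernel} consists of a Borel set $M_0$ of full measure and bounded operators $\h_t(x,y)$ on $\Hi_n$, with matrix entries that are Borel in $(x,y)\in M_0^2$, such that the following hold for all $s,t>0$ and all $x,y\in M_0$.
\begin{enumerate}[label=\textnormal{\alph*.}]
\item \textnormal{\textsc{Symmetry.}} $\h_t(x,y)^*=\h_t(y,x)$.
\item \textnormal{\textsc{Domination.}} $\|\h_t(x,y)\|\le\e^{-Kt}\,\p_t(x,y)$.
\item \textnormal{\textsc{Chapman--Kolmogorov equation.}} For every $v\in\Hi_n$,
\[
\h_{s+t}(x,y)v=\int_M\h_s(x,z)\,\h_t(z,y)v\dd\m(z).
\]
\item \textnormal{\textsc{Representation.}} For every $p\in[1,\infty]$ and $\omega\in L^p(T^*M)$,
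\[
\HH_t\omega=\int_M\h_t(\cdot,z)\,\omega(z)\dd\m(z)\quad\m\text{-a.e.}
\]
\end{enumerate}
\end{definition}

The next proof adapts the classical construction through point evaluations \cite{Gri}, with \eqref{HSU} replacing elliptic regularity.

\begin{theorem}[Existence and uniqueness]\label{Th:kernel}
A pointwise heat kernel exists. Any two agree on $(0,\infty)\times M_1^2$ for a Borel set $M_1$ of full measure.
\end{theorem}

\begin{proof}
\step{1}{Point evaluations.} Let $\mathscr V\subset L^2(T^*M)$ be a countable dense vector space over the rationals which is invariant under $\HH_s$ for rational $s>0$. Fix Borel versions of its elements. Let $M_0$ be the set of all $x$ at which $\omega\mapsto\omega(x)$ is rationally linear on $\mathscr V$ and $|\HH_s\omega(x)|\le\e^{-Ks}\PP_s|\omega|(x)$ for all $\omega\in\mathscr V$ and rational $s>0$. It has full measure by \eqref{HSU}.

Let $x\in M_0$. Since $\p_s(x,\cdot)\in L^2(M)$, the map $\omega\mapsto\HH_s\omega(x)$ extends to a bounded operator $\ev_{s,x}\colon L^2(T^*M)\to\Hi_n$. For real $t>0$, put $\ev_{t,x}:=\ev_{s,x}\HH_{t-s}$, which does not depend on the rational $s\in(0,t)$. Then for all $s,t>0$ and $\omega\in L^2(T^*M)$,
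\begin{equation}\label{eval}
\ev_{s+t,x}=\ev_{s,x}\HH_t,\qquad|\ev_{t,x}\omega|\le\e^{-Kt}\,\PP_t|\omega|(x),
\end{equation}
and $x\mapsto\ev_{t,x}\omega$ is a Borel version of $\HH_t\omega$. By duality, \eqref{eval} implies
\begin{equation}\label{evaldual}
|\ev_{t,x}^*v|\le\e^{-Kt}\,\p_t(x,\cdot)\,|v|\quad\m\text{-a.e.}
\end{equation}

\step{2}{The kernel.} Set $\h_t(x,y):=\ev_{s,x}\ev_{t-s,y}^*$. By \eqref{eval} and self-adjointness of the heat flow, this does not depend on $s\in(0,t)$. The entries $\langle\ev^*_{s,x}v,\ev^*_{t-s,y}v'\rangle_{L^2}$ are Borel in $(x,y)$, since $L^2(T^*M)$ is separable. Symmetry is clear. Domination follows from \eqref{evaldual} and Chapman--Kolmogorov's equation for $\p$. As $\ev_{t,y}^*v=\HH_s\ev_{t-s,y}^*v$, the form $\ev_{t,y}^*v$ is represented by $\h_t(\cdot,y)v$. Consequently,
\begin{equation}\label{evalkernel}
\ev_{t,x}\omega=\int_M\h_t(x,z)\,\omega(z)\dd\m(z).
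\end{equation}
This gives Chapman--Kolmogorov's equation and the representation for $p=2$. The latter extends to $p<\infty$ by domination and density, and to $p=\infty$ by duality.

\step{3}{Uniqueness.} Let $\tilde\h$ be another such kernel. For every $t$, the representation gives $\tilde\h_t=\h_t$ $\m^{\otimes2}$-a.e. Hence there is a set $M_1$ of full measure such that $\tilde\h_s(x,\cdot)=\h_s(x,\cdot)$ $\m$-a.e.~for all $x\in M_1$ and rational $s>0$. For $x,y\in M_1$ and rational $s<t/2$, the formula
\[
\h_t(x,y)v=\int_{M^2}\h_s(x,z)\,\h_{t-2s}(z,z')\,\h_s(y,z')^*v\dd\m^{\otimes2}(z,z')
\]
and its analogue for $\tilde\h$ have the same right side.
\end{proof}

\subsection{Lower bounds on the diagonal}

\begin{lemma}\label{Le:L1}
For $\m$-a.e.~$x$ and every $v\in\Hi_n$,
\[
\lim_{t\to0}\int_M|\h_t(y,x)v-\p_t(x,y)\,v|\dd\m(y)=0.
\]
\end{lemma}

\begin{proof}
If $\omega=\HH_s\eta$ with $s>0$, then $\ev_{t,x}\omega=\ev_{s,x}\HH_t\eta\to\omega(x)$ for $\m$-a.e.~$x$. Such forms are dense. By \eqref{eval} and Stein's maximal inequality, the convergence therefore holds for every $\omega\in L^2(T^*M)$. Take $\omega=\One_B\,v$ for a ball $B$, and write $\h_t(y,x)v=\p_t(x,y)\,q(y)$. By \eqref{evalkernel} and \eqref{Lebpt}, $\int\langle q,v\rangle\dd\nu_t^x\to|v|^2$ for $\m$-a.e.~$x\in B$. Since $|q|\le\e^{-Kt}|v|$, we get $\int|q-v|^2\dd\nu_t^x\to0$. By domination, it is enough to treat countably many $B$ and $v$.
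\end{proof}

\begin{proposition}\label{Pr:lower}
Let $F\in\T^k$ and $E$ be as in Lemma \ref{Le:ac}. For $\m$-a.e.~$x\in E$ and every unit vector $v\in\Hi_n$,
\[
\liminf_{t\to0}\,(4\pi t)^{k/2}\,\langle\h_t(x,x)v,v\rangle\ge\theta_E(x)^{-1}.
\]
\end{proposition}

\begin{proof}
Let $\phi\in C_c(\R^k)$. Since $\langle\h_{2t}(x,x)v,v\rangle=\int|\h_t(y,x)v|^2\dd\m(y)$,
\[
\Big[\int_E\langle\h_t(y,x)v,v\rangle\,\phi(\xi_t(y))\dd\m(y)\Big]^2\le\langle\h_{2t}(x,x)v,v\rangle\int_E\phi(\xi_t)^2\dd\m.
\]
For $\m$-a.e.~$x\in E$ we have $\nu_t^x[E]\to1$, so the left side tends to $(\int\phi\gamma)^2$ by Lemmata \ref{Le:L1} and \ref{Le:CLT}. By Lemma \ref{Le:ac}, the last integral equals $(2t)^{k/2}(\theta_E(x)\int\phi^2+o(1))$. Now let $\phi\to\gamma$ in $L^2(\R^k)$ and use $\int\gamma^2=(4\pi)^{-k/2}$.
\end{proof}

If $n=\infty$, then for each $k$, countably many such sets $E$ cover almost all of $M$. This gives the second half of Theorem \ref{B}.

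\begin{corollary}\label{Cor:infinite}
If $n=\infty$, then $t^k\langle\h_t(x,x)v,v\rangle\to\infty$ as $t\to0$ for $\m$-a.e.~$x$, every $k\in\N$ and every $v\ne0$.
\end{corollary}

\section{Short-time asymptotics in finite rank}\label{S5}

In this section we assume $n<\infty$, except in Corollary \ref{Cor:BG}, where this is part of the claim.

\subsection{The logarithmic gradient of the functional heat kernel}
By Lemma \ref{Le:local}, there is a Borel map $S_t\colon M^2\to\R^n$ with $S_t(x,\cdot)=\nabla\log\p_t(x,\cdot)$. In the next lemma we integrate in the variable which is not differentiated.

\begin{lemma}\label{Le:score}
For $\m$-a.e.~$y$ and every $v\in\R^n$,
\begin{equation}\label{Fisher}
\int_M\langle S_t(\cdot,y),v\rangle^2\dd\nu_t^y\le\frac{|v|^2}{2\tau_t}.
\end{equation}
Moreover, for every $f\in\T$, as $t\to0$,
\begin{equation}\label{regress}
\int_{M^2}\big|f(x)-f(y)-2t\,\langle S_t(x,y),\nabla f(y)\rangle\big|^2\dd\mu_t=O(t^2).
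\end{equation}
\end{lemma}

\begin{proof}
If $g$ is bounded with bounded support, then $\PP_tg=\int g(x)\,\p_t(x,\cdot)\dd\m(x)$ is a Bochner integral in $W^{1,2}(M)$. Hence, for $\m$-a.e.~$y$, the map $S_t(\cdot,y)$ is $\nu_t^y$-integrable on bounded sets, and
\begin{equation}\label{scoreid}
\nabla\PP_tg(y)=\int_Mg\,S_t(\cdot,y)\dd\nu_t^y.
\end{equation}
By \eqref{RP}, the norm of this vector is at most $(2\tau_t)^{-1/2}\|g\|_{L^2(\nu_t^y)}$. Let $g$ run through the rational simple functions over a countable ring of bounded sets which generates the Borel sets. Then \eqref{Fisher} follows by duality. By truncation, \eqref{RP} and \eqref{Fisher}, the identity \eqref{scoreid} extends to all bounded $g$. For $g=1$ it says that $S_t(\cdot,y)$ has mean zero.

Now expand the square in \eqref{regress}. By \eqref{incr}, \eqref{scoreid} and \eqref{Fisher}, the integral is at most
\[
2t\,\|\nabla f\|_2^2-4t\int_M\langle\nabla\PP_tf,\nabla f\rangle\dd\m+\frac{2t^2}{\tau_t}\,\|\nabla f\|_2^2.
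\]
This is $O(t^2)$, because $\int\langle\nabla\PP_tf,\nabla f\rangle\dd\m\ge\|\nabla f\|_2^2-t\,\|\Delta f\|_2^2$.
\end{proof}

Fix $F\in\T^n$, a ball $B_R(z)$ and $\delta>0$. Let $E_0$ be the set of $F$-regular points in $B_R(z)\cap\{\det\Gamma\ge\delta\}$. Constants may depend on these data, but not on $t$ or on $x\in E_0$. Define
\[
w_t^x:=\log\frac{\p_t(x,\cdot)}{\p_t(x,x)}+\frac{|\xi_t^x|^2}2,\qquad a_t(x):=\sqrt t\int_M|\nabla w_t^x|\dd\nu_t^x.
\]
For a linear chart of Euclidean space, $w_t^x$ vanishes identically.

\begin{proposition}\label{Pr:grad}
For all small $t$, we have $\int_{E_0}a_t\dd\m\le C\sqrt t$.
\end{proposition}

\begin{proof}
Let $J(y)$ be the $n\times n$ matrix with rows $\nabla f_i(y)$, so that $\Gamma=JJ^\top$. Put
\[
W(x,y):=F(x)-F(y)-2t\,J(y)\,S_t(x,y).
\]
Then $\|W\|_{L^2(\mu_t)}\le Ct$ by \eqref{regress}. Writing $J=J(y)$, the chain rule gives
\begin{align*}
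\nabla w_t^x(y)&=S_t-\frac1{2t}\,J^\top\Gamma(x)^{-1}(F(x)-F(y))\\
&=\big(\Id-J^\top\Gamma(x)^{-1}J\big)\,S_t-\frac1{2t}\,J^\top\Gamma(x)^{-1}\,W.
\end{align*}
The matrix $T:=\Gamma(x)^{-1/2}J$ is \emph{square}. So $\Id-T^\top T$ has the same norm as
\[
\Id-TT^\top=\Gamma(x)^{-1/2}\,(\Gamma(x)-\Gamma(y))\,\Gamma(x)^{-1/2}.
\]
For $x\in E_0$, we conclude that
\[
|\nabla w_t^x(y)|\le C\,|\Gamma(x)-\Gamma(y)|\,|S_t(x,y)|+C\,t^{-1}\,|W(x,y)|.
\]
We claim that both terms have bounded $\mu_t$-integral over $E_0\times M$. For the second, this follows from $\mu_t[E_0\times M]=\m[E_0]<\infty$. For the first, \eqref{Fisher} gives
\[
\int_{M\times U}|S_t|^2\dd\mu_t\le\frac{n\,\m[U]}{2\tau_t}
\]
for every Borel set $U$. Together with \eqref{incr} for the entries of $\Gamma$, this bounds the integral over $E_0\times B_{R+1}(z)$. For $j\ge1$, the annulus $B_{R+j+1}(z)\setminus B_{R+j}(z)$ contributes at most $Ct^{-1/2}\exp(Cj^2-j^2/8t)$, by Cauchy--Schwarz's inequality, \eqref{DG} and the volume growth bound. The sum over $j$ is bounded for small $t$.
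\end{proof}

Let $t_j:=j^{-4}$. Then $\sum_j\sqrt{t_j}<\infty$ and $t_{j+1}/t_j\to1$. By Proposition \ref{Pr:grad}, the sets
\[
E_l:=\{x\in E_0:\ a_{t_j}(x)\to0,\ a_{t_j}(x)\le1\text{ for all }j\ge l\},\quad l\in\N,
\]
exhaust $E_0$ up to a null set. Discarding a null set, we take them to be Borel.

\begin{proposition}\label{Pr:shape}
There are constants $C_0,D\ge1$ such that for all $l\in\N$, $x\in E_l$ and $\Lambda\ge1$, the following hold.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item \textnormal{\textsc{Tightness.}} $\nu_t^x[M\setminus B_{\Lambda\sqrt t}(x)]\le C_0/\Lambda$ for $t\le t_l$.
\item \textnormal{\textsc{Doubling.}} $\m[B_{2r}(x)]\le2^D\,\m[B_r(x)]$ for $r\le\sqrt{t_l}$.
\item \textnormal{\textsc{Gaussian shape.}} $\sup\{|w_t^x(y)|:y\in E_l\cap B_{\Lambda\sqrt t}(x)\}\to0$ along $t=t_j$.
\item \textnormal{\textsc{Infinitesimal isometry.}} $|F(y)-F(x)|_x/\met(x,y)\to1$ as $y\to x$ in $E_l\setminus\{x\}$.
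\end{enumerate}
\end{proposition}

\begin{proof}
\step{1}{Tightness.} We have $|\nabla\xi_t|\le Ct^{-1/2}$. Also $\int|\xi_t|^2\dd\nu_t^x\le C$, by \eqref{LP} and $|\PP_tF-F|\le Ct$. Thus, for $t=t_j$ with $j\ge l$,
\[
\|\nabla\p_t(x,\cdot)\|_1\le\int_M\big[|\nabla w_t^x|+|\xi_t|\,|\nabla\xi_t|\big]\dd\nu_t^x\le Ct^{-1/2}.
\]
By \eqref{BE}, the bound extends to all $t\le t_l$. The function $g:=(\Lambda\sqrt t-\met(x,\cdot))^+$ is $1$-Lipschitz, and $\partial_s\PP_sg(x)=-\int\langle\nabla g,\nabla\p_s(x,\cdot)\rangle\dd\m$. Therefore
\[
\Lambda\sqrt t\;\nu_t^x[M\setminus B_{\Lambda\sqrt t}(x)]\le g(x)-\PP_tg(x)\le C_0\sqrt t.
\]

\step{2}{Doubling.} Let $r=2C_0\sqrt t$ with $t\le t_l$. By (i), $\nu_{t/2}^x[B_r(x)]\ge1/2$. Lemma \ref{Le:local} now gives
\[
\frac1{C\,\m[B_r(x)]}\le\p_t(x,x)\le\frac C{\m[B_{2r}(x)]},
\]
which proves (ii). Using Lemma \ref{Le:local} once more, for small $t$ we have
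\begin{equation}\label{twosided}
C_\Lambda^{-1}\le\m[B_{\sqrt t}(x)]\,\p_t(x,\cdot)\le C_\Lambda,\quad\Lip(w_t^x)\le C_\Lambda\,t^{-1/2}\quad\text{on }B_{\Lambda\sqrt t}(x).
\end{equation}

\step{3}{Gaussian shape.} Let $\psi:=\arctan w_t^x$. Let $\zeta\colon M\to[0,1]$ be $t^{-1/2}$-Lipschitz, equal to $1$ on $B_{\Lambda\sqrt t}(x)$ and to $0$ outside $B_{(\Lambda+1)\sqrt t}(x)$. By \eqref{LP}, \eqref{twosided} and (i), the $\nu_t^x$-variance of $\zeta\psi$ is at most
\[
Ct\int_M\big[\zeta^2\,|\nabla w_t^x|^2+|\nabla\zeta|^2\big]\dd\nu_t^x\le C_\Lambda\,a_t(x)+C/\Lambda.
\]
Also $\int(1-\zeta)^2\psi^2\dd\nu_t^x\le C/\Lambda$. Since $\Lambda$ is arbitrary, the variance $\sigma_t^2$ of $\psi$ tends to zero along $t=t_j$.

Let $y\in E_l\cap B_{\Lambda\sqrt t}(x)$ and $\eta\in(0,1)$. By \eqref{twosided} and (ii) at $y$, we have $\nu_t^x[B_{\eta\sqrt t}(y)]\ge c(\Lambda,\eta)>0$ for small $t$, uniformly in $y$. The Lipschitz bound in \eqref{twosided} then yields
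\[
\Big|\psi(y)-\int_M\psi\dd\nu_t^x\Big|\le C_\Lambda\,\eta+c(\Lambda,\eta)^{-1/2}\,\sigma_t.
\]
This applies to $y=x$ as well, where $\psi$ vanishes. Letting $j\to\infty$ and then $\eta\to0$ proves (iii).

\step{4}{Lower bound in \textnormal{(iv)}.} For $y\in E_l\setminus\{x\}$ close to $x$, let $t$ be the smallest $t_j$ with $\met(x,y)<\Lambda\sqrt{t_j}$. Then $\met^2(x,y)/t\to\Lambda^2$ as $y\to x$. By (ii) at $y$, we have $\m[B_{\sqrt t}(x)]\le(4\Lambda)^D\,\m[B_{\sqrt t}(y)]$. Combining (iii), \eqref{Gauss} and the lower bound for $\p_t(x,x)$, we find
\[
\exp\Big(\!-\frac{|F(y)-F(x)|_x^2}{4t}+o(1)\Big)=\frac{\p_t(x,y)}{\p_t(x,x)}\le C_\varepsilon\,\Lambda^{D/2}\exp\Big(\!-\frac{\met^2(x,y)}{(4+\varepsilon)t}\Big),
\]
with $C_\varepsilon$ independent of $\Lambda$. Hence
\[
\liminf_{y\to x}\frac{|F(y)-F(x)|_x^2}{\met^2(x,y)}\ge\frac4{4+\varepsilon}-\frac{4\log(C_\varepsilon\Lambda^{D/2})}{\Lambda^2}.
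\]
Let $\Lambda\to\infty$ and then $\varepsilon\to0$.

\step{5}{Upper bound in \textnormal{(iv)}.} Let $t:=\met^2(x,y)$, and let $f:=\langle v,\Gamma(x)^{-1/2}F\rangle$ for a unit vector $v$. Then $|\nabla f|^2\le1+C|\Gamma-\Gamma(x)|$. By \eqref{Har} and $F$-regularity of $x$, $\PP_t|\Gamma-\Gamma(x)|\to0$ uniformly on $B_{2\sqrt t}(x)$. So $\PP_tf$ has an upper gradient bounded by $1+o(1)$ on this ball. Since $M$ is a length space and $|\PP_tf-f|\le Ct$, we get $|f(y)-f(x)|\le(1+o(1))\,\met(x,y)$, uniformly in $v$.
\end{proof}

\subsection{Rectifiability and the leading term}

\begin{theorem}[Rectifiability]\label{Th:rect}
There is a Borel set $\Reg$ of full measure, which is a countable union of bi-Lipschitz images of subsets of $\R^n$, such that $\theta(x):=\lim_{r\to0}\m[B_r(x)]/\alpha_nr^n$ exists in $(0,\infty)$ for every $x\in\Reg$, and $\m=\theta\,\Haus^n|_\Reg$.
\end{theorem}

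\begin{proof}
By Theorem \ref{Th:rank}, countably many sets $E_l$, for varying $F$, $R$ and $\delta$, cover almost all of $M$. By Proposition \ref{Pr:shape}(ii), $\limsup_{r\to0}\m[B_{2r}(x)]/\m[B_r(x)]<\infty$ for $\m$-a.e.~$x$. This implies Lebesgue's density theorem for $\m$ \cite[Sec.~3.4]{HKST}.

By Proposition \ref{Pr:shape}(iv), $E_l$ is the union over $i\in\N$ of the relatively closed sets
\[
\{x\in E_l:\ |F(y)-F(x)|\ge\met(x,y)/i\text{ for all }y\in E_l\cap B_{1/i}(x)\}.
\]
Cut these into Borel pieces $E$ of diameter less than $1/i$. Then $F|_E$ is bi-Lipschitz. Call $x\in E$ \emph{good} if it is a density point of $E$ at which Lemma \ref{Le:ac} applies. At such a point, Proposition \ref{Pr:shape}(iv) and the bi-Lipschitz property show that $|\xi_t(y)|-\met(x,y)/\sqrt{2t}\to0$, uniformly over those $y\in E$ for which one of the two terms is below a given bound. Lemma \ref{Le:ac} thus gives, for continuous $\phi$ and $\Lambda>0$,
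\begin{equation}\label{blowup}
\lim_{t\to0}\,(2t)^{-n/2}\int_{E\cap B_{\Lambda\sqrt{2t}}(x)}\phi(\xi_t)\dd\m=\theta_E(x)\int_{\{|a|<\Lambda\}}\phi(a)\dd a.
\end{equation}
Taking $\phi=1$, we see that $\theta(x)$ exists and equals $\theta_E(x)$.

Let $\Reg$ be the set of all good points of all pieces. Each piece has $\Haus^n[E]<\infty$, and $\m|_E\ll\Haus^n$ by Lemma \ref{Le:ac}. By Kirchheim's theorem \cite{Kir}, $\Haus^n[E\cap B_r(x)]/\alpha_nr^n\to1$ for $\Haus^n$-a.e.~$x\in E$. Hence the density of $\m|_E$ w.r.t.~$\Haus^n$ equals $\theta$ at $\Haus^n$-a.e.~good point.
\end{proof}

\begin{theorem}[Short-time asymptotics]\label{Th:asymp}
For $\m$-a.e.~$x$, we have $(4\pi t)^{n/2}\,\p_t(x,x)\to\theta(x)^{-1}$ as $t\to0$, and \eqref{diag} and \eqref{offdiag} hold.
\end{theorem}

\begin{proof}
Let $x$ be a good point of a piece $E$ from the previous proof. Discarding a null set, we assume that $\nu_t^x[E]\to1$ and that Lemma \ref{Le:L1} and Proposition \ref{Pr:lower} apply at $x$. Write $\theta:=\theta(x)$ and $B:=B_{\Lambda\sqrt{2t}}(x)$.

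\step{1}{The diagonal.} By Proposition \ref{Pr:shape}(iii) and \eqref{blowup}, along $t=t_j$,
\[
1\ge\nu_t^x[E\cap B]=(2t)^{n/2}\,\p_t(x,x)\,\Big[\theta\int_{\{|a|<\Lambda\}}\e^{-|a|^2/2}\dd a+o(1)\Big].
\]
As $\Lambda$ is arbitrary, $\limsup\,(4\pi t)^{n/2}\p_t(x,x)\le\theta^{-1}$ along $t_j$. The same holds as $t\to0$, because $\p_t(x,x)$ is monotone and $t_{j+1}/t_j\to1$. For every unit vector $v$ we have $\langle\h_t(x,x)v,v\rangle\le\e^{-Kt}\p_t(x,x)$, and Proposition \ref{Pr:lower} gives the matching lower bound for the left side. Hence both sides, multiplied by $(4\pi t)^{n/2}$, tend to $\theta^{-1}$. Since $\h_t(x,x)$ is symmetric, \eqref{diag} follows.

\step{2}{Off the diagonal.} Put $g_t:=\theta^{-1}(4\pi t)^{-n/2}\e^{-\met^2(x,\cdot)/4t}$. By Lemma \ref{Le:L1} and symmetry, it suffices to prove $\|\p_t(x,\cdot)-g_t\|_1\to0$. For $\phi\in C_c(\R^n)$, let $\psi_t:=\theta^{-1}(2t)^{-n/2}\,\One_E\,\phi(\xi_t)$. Expanding the square and using Step 1, Lemma \ref{Le:CLT} and Lemma \ref{Le:ac} for the three resulting terms, we obtain
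\[
\theta\,(2t)^{n/2}\,\|\p_t(x,\cdot)-\psi_t\|_2^2\to\int_{\R^n}(\gamma-\phi)^2\dd\Leb^n.
\]
Moreover, \eqref{blowup} and $\m[B\setminus E]=o(t^{n/2})$ give $\int_B|\psi_t-g_t|\dd\m\to\int_{\{|a|<\Lambda\}}|\phi-\gamma|\dd\Leb^n$. Since $\m[B]=O(t^{n/2})$, letting $\phi\to\gamma$ in $L^2(\R^n)$ shows $\int_B|\p_t(x,\cdot)-g_t|\dd\m\to0$. Outside $B$, the integrals of both $\p_t(x,\cdot)$ and $g_t$ tend to zero as $\Lambda\to\infty$, uniformly for small $t$. This follows from Proposition \ref{Pr:shape}(i) and from $\m[B_r(x)]\le Cr^n\e^{Cr^2}$, respectively.
\end{proof}

\begin{corollary}\label{Cor:BG}
Let $s>0$, and let $(M,\met,\Haus^s)$ be an $\RCD(K,\infty)$ space. Then $s$ is an integer, equal to the rank $n$, and the space is $\RCD(K,s)$.
\end{corollary}

\begin{proof}
Let $k\le n$ be finite. By Lemma \ref{Le:ac}, some bounded set has a Lipschitz image in $\R^k$ of positive measure. This set has positive $\Haus^k$-measure and finite $\Haus^s$-measure, so $k\le s$. Thus $n\le s$. By Theorem \ref{Th:rect}, $\Haus^s$ is concentrated on a countably $n$-rectifiable set, which forces $s=n$. Finally, by \cite[Thm.~1.1]{BG}, every $n$-rectifiable $\RCD(K,\infty)$ space with reference measure $\Haus^n$ is $\RCD(K,n)$.
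\end{proof}

\subsection{Trace inequality and Weyl's law}
Traces are understood in $[0,\infty]$.

\begin{theorem}\label{Th:Weyl}
We have
\[
\tr\HH_t\le n\,\e^{-Kt}\tr\PP_t\quad\text{for all }t>0,\qquad\liminf_{t\to0}\,(4\pi t)^{n/2}\tr\HH_t\ge n\,\Haus^n[\Reg].
\]
Suppose that $(4\pi t)^{n/2}\tr\PP_t\to\Haus^n[\Reg]<\infty$ as $t\to0$. Then $\tr\HH_t/\tr\PP_t\to n$, the spectrum of $\Hodge$ is discrete, and the number $\vec N(\lambda)$ of its eigenvalues in $[0,\lambda]$, counted with multiplicity, satisfies
\[
\lim_{\lambda\to\infty}\lambda^{-n/2}\,\vec N(\lambda)=n\,\alpha_n\,(2\pi)^{-n}\,\Haus^n[\Reg].
\]
The hypothesis holds if $\sup_{r\le1}r^n/\m[B_r(\cdot)]$ is $\m$-integrable, and in particular if $M$ is compact and $\m=\Haus^n$.
\end{theorem}

\begin{proof}
For an orthonormal basis $(\omega_i)$ of $L^2(T^*M)$,
\[
\tr\HH_t=\sum_i\int_M|\ev_{t/2,x}\omega_i|^2\dd\m(x)=\int_M\tr\h_t(x,x)\dd\m(x).
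\]
Likewise $\tr\PP_t=\int\p_t(x,x)\dd\m(x)$. The upper bound is now domination on the diagonal. The lower bound follows from \eqref{diag}, Fatou's lemma and $\int\theta^{-1}\dd\m=\Haus^n[\Reg]$.

Under the additional hypothesis the two bounds match, so $(4\pi t)^{n/2}\tr\HH_t\to n\,\Haus^n[\Reg]$. In particular $\HH_t$ is compact, and Karamata's Tauberian theorem gives the asymptotics of $\vec N$.

Under the integrability condition, the hypothesis follows from Theorem \ref{Th:asymp} and dominated convergence, since $\p_t(x,x)\le C/\m[B_{\sqrt t}(x)]$ by Lemma \ref{Le:local}. If $M$ is compact and $\m=\Haus^n$, then $r^n/\m[B_r(x)]$ is bounded for $r\le1$ and $x\in M$, by Corollary \ref{Cor:BG} and Bishop--Gromov's inequality.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AGMR} L.~Ambrosio, N.~Gigli, A.~Mondino, T.~Rajala, \emph{Riemannian Ricci curvature lower bounds in metric measure spaces with $\sigma$-finite measure}, Trans. Amer. Math. Soc. 367 (2015).
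\bibitem{AGS1} L.~Ambrosio, N.~Gigli, G.~Savar\'e, \emph{Metric measure spaces with Riemannian Ricci curvature bounded from below}, Duke Math. J. 163 (2014).
\bibitem{AGS2} L.~Ambrosio, N.~Gigli, G.~Savar\'e, \emph{Bakry--\'Emery curvature-dimension condition and Riemannian Ricci curvature bounds}, Ann. Probab. 43 (2015).
\bibitem{AHT} L.~Ambrosio, S.~Honda, D.~Tewodrose, \emph{Short-time behavior of the heat kernel and Weyl's law on $\RCD^*(K,N)$ spaces}, Ann. Global Anal. Geom. 53 (2018).
\bibitem{AT} L.~Ambrosio, D.~Trevisan, \emph{Well-posedness of Lagrangian flows and continuity equations in metric measure spaces}, Anal. PDE 7 (2014).
\bibitem{AH} T.~Ariyoshi, M.~Hino, \emph{Small-time asymptotic estimates in local Dirichlet spaces}, Electron. J. Probab. 10 (2005).
\bibitem{Bam} R.~Bamler, \emph{Entropy and heat kernel bounds on a Ricci flow background}, arXiv:2008.07093.
\bibitem{Bra} M.~Braun, \emph{Heat flow on $1$-forms under lower Ricci bounds. Functional inequalities, spectral theory, and heat kernel}, arXiv:2010.01849.
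\bibitem{Bra2} M.~Braun, \emph{Vector calculus for tamed Dirichlet spaces}, arXiv:2108.12374.
\bibitem{BG} C.~Brena, L.~Gennaioli, \emph{Improvement of the dimension bound for unweighted RCD spaces}, arXiv:2608.30684.
\bibitem{BS} E.~Bru\`e, D.~Semola, \emph{Constancy of the dimension for $\RCD(K,N)$ spaces via regularity of Lagrangian flows}, Comm. Pure Appl. Math. 73 (2020).
\bibitem{CK} B.~Chow, R.~Koirala, \emph{The Fisher metric of the Ricci flow heat kernel}, arXiv:2608.14478.
\bibitem{CN} T.~H.~Colding, A.~Naber, \emph{Sharp H\"older continuity of tangent cones for spaces with a lower Ricci curvature bound and applications}, Ann. of Math. 176 (2012).
\bibitem{DHPW} X.~Dai, S.~Honda, J.~Pan, G.~Wei, \emph{Singular Weyl's law with Ricci curvature bounded below}, arXiv:2208.13962.
\bibitem{DMR} G.~De Philippis, A.~Marchese, F.~Rindler, \emph{On a conjecture of Cheeger}, in: Measure theory in non-smooth spaces, De Gruyter, 2017.
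\bibitem{Ge} J.~Ge, \emph{Heat kernel geometry and Gromov's volume growth conjecture}, arXiv:2608.13553.
\bibitem{Gig} N.~Gigli, \emph{Nonsmooth differential geometry --- an approach tailored for spaces with Ricci curvature bounded from below}, Mem. Amer. Math. Soc. 251 (2018).
\bibitem{GP1} N.~Gigli, E.~Pasqualetto, \emph{Behaviour of the reference measure on RCD spaces under charts}, Comm. Anal. Geom. 29 (2021).
\bibitem{GP2} N.~Gigli, E.~Pasqualetto, \emph{Equivalence of two different notions of tangent bundle on rectifiable metric measure spaces}, Comm. Anal. Geom. 30 (2022).
\bibitem{Gri} A.~Grigor'yan, \emph{Heat kernel and analysis on manifolds}, AMS/IP, 2009.
\bibitem{HKST} J.~Heinonen, P.~Koskela, N.~Shanmugalingam, J.~Tyson, \emph{Sobolev spaces on metric measure spaces}, Cambridge Univ. Press, 2015.
\bibitem{KM} M.~Kell, A.~Mondino, \emph{On the volume measure of non-smooth spaces with Ricci curvature bounded below}, Ann. Sc. Norm. Super. Pisa 18 (2018).
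\bibitem{Kir} B.~Kirchheim, \emph{Rectifiable metric spaces: local structure and regularity of the Hausdorff measure}, Proc. Amer. Math. Soc. 121 (1994).
\bibitem{Kuw} K.~Kuwae, \emph{Hess--Schrader--Uhlenbrock inequality for the heat semigroup on differential forms over Dirichlet spaces tamed by distributional curvature lower bounds}, arXiv:2310.10671.
\bibitem{Li} H.~Li, \emph{Dimension-free Harnack inequalities on $\RCD(K,\infty)$ spaces}, J. Theoret. Probab. 29 (2016).
\bibitem{Mal} P.~Malliavin, \emph{Stochastic calculus of variation and hypoelliptic operators}, in: Proc. Internat. Symp. on Stochastic Differential Equations (Kyoto, 1976), Wiley, 1978.
\bibitem{Mis} K.~Misumi, \emph{Stochastic parallel transport along Markov processes: I. General theory}, arXiv:2611.11134.
\bibitem{MN} A.~Mondino, A.~Naber, \emph{Structure theory of metric measure spaces with lower Ricci curvature bounds}, J. Eur. Math. Soc. 21 (2019).
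\bibitem{Ren} T.~Ren, \emph{The regular set of Ricci limit spaces}, arXiv:2610.41449.
\bibitem{Sav} G.~Savar\'e, \emph{Self-improvement of the Bakry--\'Emery condition and Wasserstein contraction of the heat flow in $\RCD(K,\infty)$ metric measure spaces}, Discrete Contin. Dyn. Syst. 34 (2014).
\bibitem{Ste} E.~M.~Stein, \emph{Topics in harmonic analysis related to the Littlewood--Paley theory}, Princeton Univ. Press, 1970.
\bibitem{Stu} K.-T.~Sturm, \emph{On the geometry of metric measure spaces. I}, Acta Math. 196 (2006).
\bibitem{Tam} L.~Tamanini, \emph{From Harnack inequality to heat kernel estimates on metric measure spaces and applications}, preprint (2019).
\bibitem{ZZ} H.-C.~Zhang, X.-P.~Zhu, \emph{Weyl's law on $\RCD^*(K,N)$ metric measure spaces}, arXiv:1701.01967.
\end{thebibliography}

\end{document}
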